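\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\vn}{\operatorname{VN}}
\newcommand{\an}{^{-1}}

\begin{document}

\title[The Choquet--Deny theorem and complete mixing]{Harmonic operators, the Choquet--Deny theorem and the complete mixing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the second countable locally compact groups for which the Choquet--Deny theorem holds, equivalently, for which the harmonic operators always form an algebra. The only obstruction is the presence of a closed subgroup of a kind that we call absorbing. The criterion applies to the measures with a given semigroup as support, and also to those in a given class closed under convolution, such as the class of Haar measure. For groups with distal quotients, in particular for all nilpotent groups, it reduces to a topological form of the infinite conjugacy class property. We show that the Choquet--Deny theorem for adapted measures does not pass to closed subgroups. Finally, we give a negative solution to the complete mixing problem: every simply connected nilpotent Lie group of step three carries a probability measure that is weakly mixing but not mixing.
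\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group, let $\mu$ be a probability measure on $G$, and let $G_\mu$ be the closed subgroup generated by its support. The $\mu$-harmonic functions are the fixed points in $L^\infty(G)$ of the operator
\[
(P_\mu f)(g)=\int_G f(gs)\,d\mu(s);
\]
they form a space $\cl H(\mu)$. This operator has a natural extension to $\cl B(L^2(G))$, whose fixed points form the space $\widetilde{\cl H}(\mu)$ of harmonic operators. Izumi \cite{iz} and Jaworski and Neufang \cite{jn} identified the second space with the crossed product of the first by $G$. Anoussis, Katavolos and Todorov \cite{akt} expressed this by saying that $\cl H(\mu)$ generates $\widetilde{\cl H}(\mu)$ as a $\vn(G)$-bimodule. They proved the same for families of measures on abelian, compact and weakly amenable discrete groups, and Crann and Neufang \cite{cn} did so for groups with the approximation property.

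These results reduce the study of harmonic operators to that of harmonic functions. There the first question is whether
\[
\cl H(\mu)=L^\infty(G/G_\mu). \tag{$\ast$}
\]
For abelian groups this is the theorem of Choquet and Deny \cite{cd}. In general, $(\ast)$ holds precisely when $\widetilde{\cl H}(\mu)$ is a subalgebra of $\cl B(L^2(G))$.

The validity of $(\ast)$ has been studied for one class of groups at a time. Spread out measures on almost connected groups were treated by Azencott \cite{az}, Guivarc'h \cite{gu} and Jaworski \cite{j1}. For arbitrary measures, Guivarc'h proved $(\ast)$ on nilpotent groups of step two, and Jaworski and Raja \cite{jr} settled the case of compactly generated totally disconnected groups of polynomial growth. Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{fhtv}, completing work of Jaworski \cite{j2}, showed that a countable group satisfies $(\ast)$ for all $\mu$ if and only if it has no non-trivial quotient with infinite conjugacy classes (ICC). Recently B\'enard and Frisch \cite{bf} classified the connected Lie groups on which $(\ast)$ holds for all adapted measures, and discovered that it can fail on nilpotent ones.

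A second problem concerns the powers of $\mu$. Let $L^1_0(G)$ be the ideal of integrable functions with integral zero. Following \cite{ro,lw}, $\mu$ is called \emph{ergodic}, \emph{weakly mixing} or \emph{mixing} if, respectively,
\[
\Big\|\frac1n\sum_{k=1}^n u*\mu^k\Big\|_1\to0,\qquad
\frac1n\sum_{k=1}^n|\langle f,u*\mu^k\rangle|\to0,\qquad
\|u*\mu^n\|_1\to0
\]
for all $u\in L^1_0(G)$ and $f\in L^\infty(G)$. Ergodicity means that $\cl H(\mu)$ consists of the constants. The \emph{complete mixing problem} asks whether weak mixing implies mixing; see \cite{lw,j3,ag}. The answer is positive for spread out measures, by the zero-two law, and for groups with small invariant neighbourhoods \cite{j3}. To our knowledge the general case has remained open.

This leaves two questions. Which locally compact groups satisfy the Choquet--Deny theorem? Does weak mixing imply mixing? We answer both by means of one construction.

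Say that a closed subgroup $H$ \emph{absorbs} a finite set $F\subseteq G$ if, for every compact set $C$ disjoint from $H$, there is $h\in G$ such that
\[
E\an CE\cap H=\emptyset,\qquad\text{where } E=\{e\}\cup hF .
\]
Call $H$ \emph{absorbing} if, for every $k$ and a dense set of $(y_1,\dots,y_k)\in G^k$, it absorbs the set of all products $y_{i_1}\cdots y_{i_r}$ with distinct indices. Examples are the trivial subgroup of an ICC group, the dilations in the $ax+b$ group, and the minimal parabolic subgroups of a semisimple Lie group. In Sections \ref{s_abs} and \ref{s_con} we prove:
\begin{quote}\itshape
Every non-degenerate probability measure on $G$ is ergodic if and only if $G$ has no proper absorbing subgroup.
\end{quote}
No structural hypothesis is placed on $G$. The full statements, Theorems \ref{th_supp} and \ref{th_class}, also cover degenerate measures and measures in a prescribed class.

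In general the criterion is a statement about subgroups, and we do not reduce it to a list of forbidden quotients. In Section \ref{s_dis} we carry out this reduction for groups whose quotients are distal, a class containing all discrete groups and all nilpotent groups. There we also answer a question from \cite{jr}, by exhibiting a group on which $(\ast)$ holds for all adapted measures but not for all measures. In Section \ref{s_mix} we prove:
\begin{quote}\itshape
Every simply connected nilpotent Lie group of step three carries a probability measure of full support that is weakly mixing but not mixing.
\end{quote}
The consequences for harmonic operators are drawn in Section \ref{s_op}.

The use of record times and of rare ``switching'' elements in Section \ref{s_con} comes from \cite{fhtv}; see also \cite{ek}. That singular measures can defeat the Choquet--Deny theorem on nilpotent Lie groups was first shown in \cite{bf}.

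\section{Preliminaries}

All groups are locally compact and second countable, and quotients are taken by closed normal subgroups. We fix a compatible right invariant metric with compact closed balls and write $|g|$ for the distance from $g$ to $e$.

A probability measure $\mu$ is \emph{adapted} if $G_\mu=G$, and \emph{non-degenerate} if its support generates a dense subsemigroup. It is a \emph{Choquet--Deny measure} if $(\ast)$ holds. Thus $\mu$ is ergodic if and only if it is an adapted Choquet--Deny measure. A bounded function $f$ is \emph{left uniformly continuous} if
\[
\omega_f(\delta):=\sup\{|f(xg)-f(g)|: g\in G,\ |x|\le\delta\}\to0\quad\text{as }\delta\to0 .
\]
Convolution on the left by an approximate unit shows that such functions are weak* dense in $\cl H(\mu)$, so it is enough to test $(\ast)$ on them.

If $\mu$ is not a Choquet--Deny measure, then neither is $\sum_{n\ge1}2^{-n}\mu^n$, whose support is the closed semigroup generated by the support of $\mu$. There is therefore no loss in considering measures whose support is a semigroup.

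We write $X_n=\xi_1\cdots\xi_n$, with $X_0=e$, for the random walk with independent increments $\xi_i$ of law $\mu$. If $f$ is bounded, continuous and harmonic, then $(f(gX_n))_n$ is a martingale for every $g$.

\begin{lemma}\label{l_trap}
Let $A\subseteq G$ be $\sigma$-compact, and suppose that $p:=\bb P(X_n\in A\text{ for all }n)>1/2$. If $G_\mu\not\subseteq\overline{AA\an}$, then $\mu$ is not a Choquet--Deny measure.
\end{lemma}

\begin{proof}
Choose $z\in G_\mu$ and an open neighbourhood $U$ of $e$ with $U\an Uz\cap AA\an=\emptyset$. Then $UA\cap UzA=\emptyset$. The function $f(g)=\bb P(gX_n\in UA\text{ for all large }n)$ is Borel and harmonic. It is at least $p$ on $U$ and at most $1-p$ on $Uz$, so it is not invariant under right translation by $z$.
\end{proof}

A \emph{word} in $k$ letters is a sequence $W=(i_1,\dots,i_r)$ of \emph{distinct} elements of $\{1,\dots,k\}$, where $r\ge0$. For $y\in G^k$ we put $W(y)=y_{i_1}\cdots y_{i_r}$, and we let $\cl W(y)$ be the finite set of all these products. It contains $e$.

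Let $B(G)$ be the normal subgroup of elements whose conjugacy class is relatively compact. It is $\sigma$-compact, being the union of the sets $\{x:|gxg\an|\le n\text{ for all }g\}$. The group $G$ is \emph{distal} if $e$ is not in the closure of any conjugacy class other than $\{e\}$. Discrete groups are distal. So are nilpotent groups, as one sees from the upper central series.

\section{Absorbing subgroups}\label{s_abs}

Let $H$ be a closed subgroup of $G$, and let $F\subseteq G$ and $C\subseteq G\setminus H$ be compact. We call $h\in G$ a \emph{switch} for $(F,C)$ if
\[
E\an CE\cap H=\emptyset,\qquad\text{where }E=\{e\}\cup hF .
\]
Equivalently, every element of $C$ moves the subset $EH/H$ of $G/H$ off itself.

\begin{definition}\label{d_abs}
(i) Let $S\subseteq G$ be a closed subsemigroup. We say that $H$ \emph{absorbs $F$ along $S$} if, for every compact $C\subseteq G\setminus H$, there is a switch for $(F,C)$ in $S$. We call $H$ \emph{$S$-absorbing} if, for every $k$, it absorbs $\cl W(y)$ along $S$ for a dense set of $y\in S^k$. When $S=G$ we omit the reference to $S$.

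(ii) Let $m$ be a probability measure with support $S$. We call $H$ \emph{$m$-absorbing} if, for every compact $C\subseteq G\setminus H$ and every $\epsilon>0$, there are a compact set $F\ni e$ with $m(F)>1-\epsilon$ and a switch for $(F,C)$ in $S$.
\end{definition}

\begin{theorem}\label{th_supp}
Let $S$ be a non-empty closed subsemigroup of $G$. The following are equivalent:
\begin{enumerate}
\item[(i)] every probability measure with support $S$ is a Choquet--Deny measure;
\item[(ii)] every $S$-absorbing subgroup of $G$ contains $S$.
\end{enumerate}
In particular, every non-degenerate probability measure on $G$ is ergodic if and only if $G$ has no proper absorbing subgroup.
\end{theorem}

\begin{theorem}\label{th_class}
Let $m$ be a probability measure on $G$ with $m*m\ll m$. The following are equivalent:
\begin{enumerate}
\item[(i)] every probability measure equivalent to $m$ is a Choquet--Deny measure;
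\item[(ii)] every $m$-absorbing subgroup of $G$ contains the support of $m$.
\end{enumerate}
\end{theorem}

Theorem \ref{th_class} applies, for instance, to the class of Haar measure and to the class of counting measure on a countable subgroup. In this section we prove the implications (ii)$\Rightarrow$(i).

\begin{lemma}\label{l_stab}
Let $G$ act continuously on a metric space, let $H$ be the stabiliser of a point $b$, and let $C\subseteq G\setminus H$ be compact. There is a neighbourhood $U$ of $b$ such that $h$ is a switch for $(F,C)$ whenever $hFb\subseteq U$.
\end{lemma}

\begin{proof}
By compactness, $CU\cap U=\emptyset$ for some neighbourhood $U$ of $b$. Let $x,x'\in\{e\}\cup hF$ and $c\in C$. If $x\an cx'\in H$, then $cx'b=xb$ lies in $CU\cap U$, which is impossible.
\end{proof}

\begin{proposition}\label{p_point}
Suppose that the support $S$ of $\mu$ is a semigroup and that $\mu$ is not a Choquet--Deny measure. Put $\hat\mu=\sum_{k\ge0}2^{-k-1}\mu^k$. There are a compact metric $G$-space, a point $b$ in it that is not fixed by $S$, and elements $h_n\in S$ such that $h_ngb\to b$ for $\hat\mu$-almost every $g$.
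\end{proposition}

\begin{proof}
Take a left uniformly continuous $f\in\cl H(\mu)$ that is not right $G_\mu$-invariant. Let $G$ act on functions by $(s\cdot\phi)(g)=\phi(gs)$, and let $\Pi$ be the closure of $G\cdot f$ for uniform convergence on compact sets. The family $G\cdot f$ is bounded and equicontinuous, so $\Pi$ is a compact metrisable $G$-space. Let $d$ be a metric on $\Pi$.

The martingale convergence theorem, applied for $g$ in a countable dense set, shows that $X_n\cdot f$ converges almost surely to a random point $\beta\in\Pi$, and that $\bb E\,\beta(g)=f(g)$ for all $g$. Let $\nu$ be the law of $\beta$. We have $\beta=X_n\cdot\beta_n$, where $\beta_n=\lim_k\xi_{n+1}\cdots\xi_k\cdot f$ has law $\nu$ and is independent of $X_n$. In particular $\mu*\nu=\nu$.

Let $g$ and $b$ have laws $\hat\mu$ and $\nu$, and be independent of each other and of the walk. Then $g\cdot b$ has law $\nu$, so the pairs $(X_n,X_ng\cdot b)$ and $(X_n,\beta)$ have the same law. Hence
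\[
\bb E\,d(X_ng\cdot b,\beta)\le\bb E\,d(X_ng\cdot b,X_n\cdot f)+\bb E\,d(X_n\cdot f,\beta)=2\,\bb E\,d(X_n\cdot f,\beta)\to0 .
\]
By Fubini's theorem there is a subsequence along which, for $\nu$-almost every $b$,
\begin{equation}\label{e_conv}
\int_G d(X_ng\cdot b,\beta)\,d\hat\mu(g)\to0\quad\text{almost surely}.
\end{equation}
The set of points fixed by $S$ does not have full measure, since otherwise $f(gs)=\bb E\,\beta(gs)=f(g)$ for all $s\in S$. So we may choose $b$ in the support of $\nu$, not fixed by $S$ and satisfying \eqref{e_conv}. With positive probability $\beta$ is as close to $b$ as we wish, and $X_n\in S$ almost surely for $n\ge1$. Thus there are $h_n\in S$ with $\int d(h_ng\cdot b,b)\,d\hat\mu(g)<2^{-n}$, and these are as required.
\end{proof}

\begin{proof}[Proof of {\rm (ii)$\Rightarrow$(i)} in Theorems \ref{th_supp} and \ref{th_class}]
Suppose that (i) fails for $\mu$. In both cases the support $S$ of $\mu$ is a semigroup. Take $b$ and $h_n$ from Proposition \ref{p_point}, and let $H$ be the stabiliser of $b$. Then $S\not\subseteq H$.

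If $y$ has law $\mu^{\otimes k}$ and $W$ has length $r$, then $W(y)$ has law $\mu^r$. So, for almost every $y$, we have $h_nW(y)b\to b$ for all $W$. Such tuples are dense in $S^k$, and Lemma \ref{l_stab} shows that $H$ is $S$-absorbing.

If $\mu$ is equivalent to $m$, Egorov's theorem gives compact sets $F\ni e$ with $m(F)$ arbitrarily close to $1$ on which $h_ngb\to b$ uniformly. By Lemma \ref{l_stab}, $H$ is $m$-absorbing.
\end{proof}

\section{The construction of measures}\label{s_con}

A \emph{mark} is a sequence $(\ell,d_1,d_2,\dots)$ of independent random positive integers. The \emph{level} $\ell$ satisfies
\[
\bb P(\ell\ge j)=\frac9{j+8},\qquad j\ge1,
\]
and the \emph{$j$-th digit} $d_j$ is uniform on $\{1,\dots,N_j\}$. Here we first choose integers $T_j\ge1$ with $\bb P(\ell\le j)^{T_j}\le2^{-j}/100$, and then put $N_j=400\cdot2^jT_j^2$. Each increment of the walk will carry its own independent mark.

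\begin{lemma}\label{l_rec}
With probability greater than $4/5$, the following holds for every $n\ge1$. If $j$ is the largest level among the first $n$ marks, then exactly one of these marks has level $j$, we have $n\le T_j$, and the $j$-th digits of these marks are distinct and greater than $3$.
\end{lemma}

\begin{proof}
For each $j$ we exclude three events. The first is that the first two marks of level at least $j$ both have level $j$; its probability is $(j+9)^{-2}$. The second is that the first $T_j$ marks all have level at most $j$. The third is that the $j$-th digits of the first $T_j$ marks are not all distinct and greater than $3$. Each of the last two has probability at most $2^{-j}/100$. The total is less than $1/9+2/100$, and outside these events the conclusion holds.
\end{proof}

Fix a non-empty closed set $S\subseteq G$ and a sequence $(q_j)$ in $S$ all of whose tails are dense in $S$. For $j\ge\ell$, the \emph{$j$-label} of a mark is $(\ell,d_\ell,\dots,d_j)$. Let $I_j$ be the finite set of $j$-labels with $\ell<j$. Deleting the last digit of a label in $I_j$ gives a $(j-1)$-label, its \emph{parent}. The remaining $j$-labels are the pairs $(j,d)$.

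At stage $j$ of the construction, every $j$-label receives a \emph{centre} in $S$ and a \emph{cell}, which is the closed ball in $S$ of radius $\epsilon_j$ about the centre. We choose, in this order:
\begin{enumerate}
\item[(a)] the centres $y=(y_i)_{i\in I_j}$, each at distance less than $\epsilon_{j-1}$ from the centre of its parent;
\item[(b)] a point $h_j\in S$, which is the centre of all labels $(j,d)$ with $d>3$;
\item[(c)] a radius $0<\epsilon_j\le2^{-j}$, so small that the cell of each $i\in I_j$ lies in the cell of its parent;
\item[(d)] the centres of $(j,1)$, $(j,2)$ and $(j,3)$. The first is $q_j$, and so are the other two unless we say otherwise.
\end{enumerate}
The cells of the labels of a mark decrease to a point $\xi\in S$. Let $\mu$ be the law of $\xi$. It gives positive mass to the cell about each $q_j$, so its support is $S$.

Let $V_j$ be the cell about $h_j$. Let $F_j$ be the union of the sets $\cl W(x)$, where $x=(x_i)_{i\in I_j}$ and each $x_i$ ranges over the cell of $i$. Put
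\begin{equation}\label{e_A}
E_j=\{e\}\cup V_jF_j,\qquad A_0=\{e\},\qquad A_j=A_{j-1}E_j,\qquad A=\bigcup_jA_j .
\end{equation}
The sets $A_j$ are compact and increasing, and $A_j$ does not depend on the choice (d) at stage $j$. As $\epsilon_j\to0$, the compact sets $E_j$ decrease to the finite set $E=\{e\}\cup h_j\cl W(y)$. Consequently, if $C$ is compact and $D$ is closed, then
\begin{equation}\label{e_small}
E\an CE\cap D=\emptyset\quad\Longrightarrow\quad E_j\an CE_j\cap D=\emptyset\ \text{ for all small }\epsilon_j .
\end{equation}

\begin{lemma}\label{l_in}
For any choices in {\rm(a)--(d)}, we have $\bb P(X_n\in A\text{ for all }n)>4/5$.
\end{lemma}

\begin{proof}
We work on the event of Lemma \ref{l_rec} and show, by induction on $n$, that $X_n\in A_j$ when $j$ is the largest of the first $n$ levels. Let $r\le n$ be the index of the mark of level $j$. Then $X_{r-1}\in A_{j-1}$, and $\xi_r\in V_j$ because its $j$-th digit exceeds $3$. The marks with indices $r+1,\dots,n$ have distinct $j$-labels, all in $I_j$. Hence $\xi_{r+1}\cdots\xi_n\in F_j$, and $X_n\in A_{j-1}V_jF_j\subseteq A_j$.
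\end{proof}

\begin{proof}[Proof of {\rm (i)$\Rightarrow$(ii)} in Theorem \ref{th_supp}]
Let $H$ be $S$-absorbing and suppose that $z\in S\setminus H$. Take a compact neighbourhood $C_0$ of $z$ disjoint from $H$, and put
\[
C_j=E_j\an C_{j-1}E_j=A_j\an C_0A_j .
\]
We make the choices so that $C_j\cap H=\emptyset$ for all $j$. Suppose that this holds for $j-1$. The tuples allowed in (a) form a non-empty open subset of $S^{I_j}$, so we can choose $y$ such that $H$ absorbs $\cl W(y)$ along $S$. Let $h_j\in S$ be a switch for $(\cl W(y),C_{j-1})$, and choose $\epsilon_j$ by \eqref{e_small}. Then $C_j\cap H=\emptyset$.

In particular $e\notin C_j$ for all $j$, that is, $C_0\cap AA\an=\emptyset$. By Lemmas \ref{l_in} and \ref{l_trap}, $\mu$ is not a Choquet--Deny measure.
\end{proof}

\begin{proof}[Proof of {\rm (i)$\Rightarrow$(ii)} in Theorem \ref{th_class}]
Let $S$ be the support of $m$, let $H$ be $m$-absorbing with $z\in S\setminus H$, and take $C_0$ as above. We use the same marks but no labels. We shall choose compact sets $F_j\ni e$ and $V_j\subseteq S$ with $m(V_j)>0$, and define $E_j$, $A_j$ and $C_j$ as before. Given a mark of level $j$, the increment has law $m$ if $d_j\le3$, and law $m(\,\cdot\,|V_j)$ otherwise. The resulting measure $\mu$ is equivalent to $m$.

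Suppose that the choices have been made below level $j$, with $C_{j-1}\cap H=\emptyset$. Consider the law of a product of $r$ independent increments conditioned to have levels less than $j$, where $1\le r\le T_j$ (there is nothing to consider if $j=1$). These laws are absolutely continuous with respect to $m$. So there are a compact set $F_j\ni e$, whose complement has mass at most $2^{-j}T_j^{-2}/100$ under each of them, and a switch $h_j\in S$ for $(F_j,C_{j-1})$. If $V_j$ is a small enough closed ball in $S$ about $h_j$, then $C_j\cap H=\emptyset$.

Outside an event of probability at most $1/100$, for every $j$, each product of consecutive increments among the first $T_j$ whose levels are all less than $j$ lies in $F_j$. The proof of Lemma \ref{l_in} now shows that the walk stays in $A$ with probability greater than $3/4$, and Lemma \ref{l_trap} applies.
\end{proof}

\section{The distal case}\label{s_dis}

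In this section $S=G$. We begin with the trivial subgroup. The following lemma plays the part that B.~H.~Neumann's covering lemma plays for discrete groups.

\begin{lemma}\label{l_esc}
Let $F\subseteq G$ be finite.
\begin{enumerate}
\item[(i)] If $B(G)=\{e\}\ne G$, there is a sequence $h_n\to\infty$ such that, for each $x\in F$, $h_nxh_n\an$ tends either to $e$ or to $\infty$.
\item[(ii)] If $G$ is distal, $B(G)\ne G$ and $F\cap B(G)=\emptyset$, there is a sequence $h_n\to\infty$ such that $h_nxh_n\an\to\infty$ for all $x\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ contains an element outside $B(G)$. The stated behaviour of its conjugates then forces $h_n\to\infty$.

Let $G$ act by conjugation on its one-point compactification, and let $u$ be an idempotent in a minimal left ideal of the enveloping semigroup \cite{aus}. Every point $ux$ lies in a minimal set. Hence either $ux=\infty$ or $ux\in B(G)$. Choose $h_n$ so that conjugation by $h_n$ converges to $u$ on the finite set $F\cup uF$. This proves (i). In case (ii), suppose that $x\in F$ and $x'=ux\ne\infty$. Since $ux'=x'$, we get $h_nx\an x'h_n\an\to e$. By distality $x=x'\in B(G)$, a contradiction.
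\end{proof}

\begin{definition}
The group $G$ is \emph{generically ICC} if, for all $k$ and all words $W,W'$ in $k$ letters, the set
\begin{equation}\label{e_bad}
\{y\in G^k: W(y)W'(y)\an\in B(G)\setminus\{e\}\}
\end{equation}
is meagre.
\end{definition}

For discrete groups this is the usual ICC property. The set \eqref{e_bad} is an $F_\sigma$, so it is meagre if and only if it has empty interior.

\begin{proposition}\label{p_triv}
Let $G\neq\{e\}$. Suppose either that $B(G)=\{e\}$, or that $G$ is distal and generically ICC. Then $\{e\}$ is absorbing. Hence $G$ carries a measure of full support that is not ergodic.
\end{proposition}

\begin{proof}
In both cases $B(G)\ne G$; in the second, compare a word of one letter with the empty word. Let $y$ be a tuple, chosen in the second case outside the sets \eqref{e_bad}. Apply Lemma \ref{l_esc} to $\cl W(y)\cl W(y)\an\setminus\{e\}$, and put $E_n=\{e\}\cup h_n\cl W(y)$. Each compact subset of $G\setminus\{e\}$ is disjoint from $E_nE_n\an$ for large $n$. So $\{e\}$ absorbs $\cl W(y)$, and Theorem \ref{th_supp} applies.
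\end{proof}

For the converse we reformulate Definition \ref{d_abs}. Exhausting $G\setminus H$ by compact sets, we see that $H$ absorbs a finite set $F$ if and only if there is a sequence $(h_n)$ such that, with $E_n=\{e\}\cup h_nF$,
\begin{equation}\label{e_seq}
\text{every cluster point of a sequence }x_n\in E_nHE_n\an\text{ lies in }H .
\end{equation}
It follows that, for a compact normal subgroup $K$, the subgroup $HK/K$ absorbs the image of $F$ in $G/K$. Also, if $N\subseteq H$ is a closed normal subgroup of $G$, then $H$ is absorbing in $G$ if and only if $H/N$ is absorbing in $G/N$.

\begin{lemma}\label{l_eq}
Suppose that $H$ absorbs the finite set $F$, and let $g,g'\in F$. Let $M$ be a closed normal subgroup on which $G$ acts through a compact group of automorphisms. If $g'\in MgH$, then $g'H=gH$.
\end{lemma}

\begin{proof}
Write $g'H=agH$ with $a\in M$, so that $a\in g'Hg\an$. Take $(h_n)$ as in \eqref{e_seq}. Passing to a subsequence, we may assume that conjugation by $h_n$ converges on $M$ to an automorphism $\alpha$. By \eqref{e_seq},
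\[
\alpha(a)\in H\cap M\qquad\text{and}\qquad\alpha\big(g(H\cap M)g\an\big)\subseteq H\cap M .
\]
The automorphism $x\mapsto\alpha(gxg\an)$ of $M$ belongs to a compact group, so its inverse is a limit of its positive powers. The inclusion above is therefore an equality. Hence $a\in gHg\an$, and $g'H=gH$.
\end{proof}

\begin{lemma}\label{l_bd}
Let $G$ be distal. Suppose that $H$ absorbs the finite set $F$, and let $g,g'\in F$. If $g'g\an\in B(G)$, then $g'H=gH$.
\end{lemma}

\begin{proof}
Let $Y$ be the closure of the conjugacy class of $g'g\an$, and let $M$ be the closed normal subgroup generated by $Y$. By a theorem of Wu and Yu \cite{wy} (see \cite[Proposition 2.4(1)]{co}), the commutators of $\overline{B(G)}$ lie in a closed subgroup in which every compact set generates a relatively compact subgroup. So the commutators of elements of $Y$ topologically generate a compact normal subgroup of $G$, modulo which $M$ is abelian and compactly generated. Dividing also by the maximal compact subgroup of this abelian group, we obtain a compact normal subgroup $K$ of $G$ with $M/K\cong\bb R^a\times\bb Z^b$. The image of $Y$ is bounded and invariant, and spans $\bb R^{a+b}$. Thus $G$ acts on $M/K$ through a compact group. Lemma \ref{l_eq}, applied in $G/K$, gives $g'\in KgH$.

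By compactness and Zorn's lemma, there is a minimal compact normal subgroup $L$ of $G$ with $g'\in LgH$. Suppose that $L\ne\{e\}$. By distality, no orbit of the conjugation action of $G$ on $L$ is dense, so this action is not ergodic for the Haar measure of $L$. The Peter--Weyl expansion of a non-constant invariant function yields a non-trivial irreducible representation of $L$ whose class has a finite $G$-orbit. Let $\sigma$ be the direct sum of the representations in this orbit, and put $L'=\ker\sigma$. Then $L'$ is normal in $G$ and $L'\ne L$. Each element of $G$ acts on $\sigma(L)\cong L/L'$ as conjugation by a unitary matrix. Lemma \ref{l_eq}, applied in $G/L'$, gives $g'\in L'gH$. This contradicts minimality, so $L=\{e\}$.
\end{proof}

\begin{theorem}\label{th_dis}
Suppose that all quotients of $G$ are distal; for instance, let $G$ be nilpotent or discrete. Then every non-degenerate probability measure on $G$ is ergodic if and only if no non-trivial quotient of $G$ is generically ICC.
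\end{theorem}

\begin{proof}
If $G/N$ is non-trivial and generically ICC, then $N$ is a proper absorbing subgroup by Proposition \ref{p_triv}.

Conversely, let $H$ be a proper absorbing subgroup. Passing to a non-trivial quotient, we may assume that $G$ acts faithfully on $G/H$. We claim that $G$ is then generically ICC. If not, some set \eqref{e_bad} contains a non-empty open set $V\subseteq G^k$. For a dense set of $(y,x)\in V\times G$, the subgroup $H$ absorbs $\cl W(y,x)$, which contains $W(y)x$ and $W'(y)x$. By Lemma \ref{l_bd},
\[
W(y)xH=W'(y)xH .
\]
By continuity this holds on all of $V\times G$. So, for $y\in V$, the element $W(y)W'(y)\an\ne e$ fixes every point of $G/H$, a contradiction. The result now follows from Theorem \ref{th_supp}.
\end{proof}

For discrete groups this is the theorem of \cite{fhtv,j2}. For non-discrete groups there is a local test.

\begin{lemma}\label{l_loc}
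Suppose that every neighbourhood of $e$ contains two elements whose commutator is not in $B(G)$. Then, for all words $W\ne W'$, the set $\{y: W(y)W'(y)\an\in B(G)\}$ is meagre. In particular, $G$ is generically ICC.
\end{lemma}

\begin{proof}
Otherwise this $F_\sigma$ set has an interior point $y$. Let $w_i$ and $w_i'$ be the products of the letters preceding $y_i$ in $W(y)$ and in $W'(y)$. Replace each $y_i$ by $x_iy_i$, with $x_i$ in a small neighbourhood $U$ of $e$. In the abstract group $G/B(G)$ we obtain
\[
\prod_{i\in W}w_ix_iw_i\an=\prod_{i\in W'}w_i'x_i{w_i'}\an ,
\]
the factors being in the order given by the words. Set all but one of the $x_i$ equal to $e$. Since $U\not\subseteq B(G)$, the two words contain the same letters, and corresponding factors are equal. Some two letters $i,j$ therefore occur in opposite orders. Setting the other variables equal to $e$, we find that $w_iUw_i\an$ and $w_jUw_j\an$ commute modulo $B(G)$. Their intersection is a neighbourhood of $e$, contrary to the hypothesis.
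\end{proof}

\begin{example}\label{ex_nil}
Let $G$ be a unipotent algebraic group of step at least three over $\bb R$ or $\bb Q_p$. The maps $t\mapsto\exp(tv)\,x\exp(-tv)$ are polynomial, so $B(G)$ is the centre. If all commutators near $e$ were central, then all commutators would be. Thus Lemma \ref{l_loc} applies, and $G$ carries a measure of full support that is not ergodic. The real case is covered by \cite{bf}.
\end{example}

Jaworski and Raja \cite[Section 3]{jr} asked whether the Choquet--Deny theorem for all adapted measures implies the theorem for all measures. The next example shows that it does not, and also that the former does not imply distality.

\begin{example}
Let $\Lambda=\bigoplus_{\bb N}\bb Z_2$ act by translation on the compact group $K=\bb Z_2^\Lambda$. Let $P_n\subseteq K$ be the finite invariant subgroup of functions that depend only on the first $n$ coordinates of $\Lambda$. The union $P$ of the $P_n$ is dense in $K$. Give $P$ the discrete topology and put
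\[
G=(K\times P)\rtimes(\Lambda\times\bb Z_2),
\]
where $\Lambda$ acts diagonally and the generator $\tau$ of $\bb Z_2$ acts by $\tau(k,p)=(k+p,p)$. We identify $K$ with the open normal subgroup $K\times\{0\}$.

Let $H$ be an absorbing subgroup of $G$ and let $p\in P_n$. For all $y_1$ in the open set $K\tau$ and all $y_2$ in the open set $K\times\{p\}$, we have $y_1y_2(y_2y_1)\an=(p,0)$. This element lies in the finite normal subgroup $P_n\times\{0\}$. Lemma \ref{l_eq} gives $y_1y_2xH=y_2y_1xH$ for a dense set of such $(y_1,y_2)$ and $x\in G$, and hence for all of them. So $(p,0)$ acts trivially on $G/H$. It follows that $K\subseteq H$.

The discrete group $G/K=(P\rtimes\Lambda)\times\bb Z_2$ has no non-trivial ICC quotient, because the elements of $P$ have finite conjugacy classes and the quotient by $P$ is abelian. By Theorems \ref{th_dis} and \ref{th_supp}, $H=G$. As $G$ is a torsion group, its adapted measures are non-degenerate. Thus all of them are ergodic.

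Now let $S$ be the closed subgroup $K\rtimes\Lambda$. It acts on $K$ by affine maps, and $\Lambda$ is the stabiliser of $0$. If $h_n\to\infty$ in $\Lambda$, then $h_nk\to0$ for every finitely supported $k\in K$. The tuples in $S$ whose $K$-components are finitely supported are dense, so $\Lambda$ is $S$-absorbing by Lemma \ref{l_stab}. Hence some measure with support $S$ is not a Choquet--Deny measure.
\end{example}

\section{The complete mixing problem}\label{s_mix}

\begin{theorem}\label{th_mix}
Let $G$ be a simply connected nilpotent Lie group of step three. There is a probability measure $\mu$ with support $G$ that is ergodic and weakly mixing, but not mixing.
\end{theorem}

We run the construction of Section \ref{s_con} in space-time, that is, in $\widetilde G=G\times\bb Z$ with $S=G\times\{1\}$. It produces a measure $\mu\times\delta_1$, where $\mu$ has support $G$, and the walk is $(X_n,n)$. We shall arrange that two walks with nearby starting points can be told apart at equal times, but that a central displacement $z$ can be exchanged for a delay $t$. The delays will grow so fast that they cannot cancel one another.

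Fix $z_0\in G\setminus\{e\}$ and a compact neighbourhood $O$ of $z_0$ with $e\notin O$. Put $C_0=O\times\{0\}$ and $C_j=E_j\an C_{j-1}E_j$.

\begin{lemma}\label{l_stage}
Suppose that the stages before $j$ have been carried out. Let $\Sigma\subseteq S$ be a finite set of central elements of $\widetilde G$. Declare some of the labels in $I_j$ whose parents have centres in $\Sigma$ to be \emph{frozen}. Let $\Delta\ni e$ and $D$ be finite central subsets of $\widetilde G$ such that
\begin{enumerate}
\item[(i)] $\sigma{\sigma'}\an\in\Delta$ whenever $\sigma$ and $\sigma'$ are products of at most $|I_j|$ elements of $\Sigma$;
\item[(ii)] $C_{j-1}\cap\Delta D=\emptyset$.
\end{enumerate}
Then the choices {\rm(a)} and {\rm(b)} at stage $j$ can be made so that each frozen label has the same centre as its parent and $C_j\cap D=\emptyset$ for all small $\epsilon_j$.
\end{lemma}

\begin{proof}
By Example \ref{ex_nil} and Lemma \ref{l_loc}, we can choose the centres of the other labels so that, for any two different words $W,W'$ in these labels, the $G$-component of $W(y)W'(y)\an$ is not in $B(G)$. Let $g_n\to\infty$ be the sequence given by Lemma \ref{l_esc}(ii) for these finitely many elements. Put $h=(g_n,1)$ and $E=\{e\}\cup h\cl W(y)$.

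The centres of frozen labels are central. So every element of $EE\an$ is of one of the forms
\[
e,\qquad (hW(y)\sigma)^{\pm1},\qquad hW(y)W'(y)\an h\an\,\sigma{\sigma'}\an ,
\]
where $W,W'$ are words in the labels that are not frozen and $\sigma,\sigma'$ are as in (i). An element of the third form with $W=W'$ lies in $\Delta$. The elements of the second form, and those of the third with $W\ne W'$, tend to infinity with $n$. By (ii), $C_{j-1}\cap EE\an D=\emptyset$ for large $n$, that is, $E\an C_{j-1}E\cap D=\emptyset$. Take $h_j=h$ and apply \eqref{e_small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_mix}]
Let $Z=[G,[G,G]]$. This is a non-trivial central vector group, and $G/Z$ has step two. Let $(z_k)_{k\ge1}$ be a sequence in $Z$ that takes each value in a countable dense subset infinitely often.

\smallskip
\emph{Step 1: the construction.} The stages are grouped in consecutive blocks. We describe the $k$-th block, which consists of the stages $a\le j\le b$. Here $a$ is the first stage not yet carried out, and $b$ is to be determined. Assume that $e\notin C_{a-1}$, and write $z=z_k$.

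Carry out (a), (b) and (c) at stage $a$ by Lemma \ref{l_stage}, with $\Sigma=\emptyset$ and $\Delta=D=\{e\}$. Then $e\notin C_a$. We claim that there are an integer $t\ge1$ and $s\in Z$ such that the central subgroup $\Gamma$ generated by $(s,1)$ and $(z,t)$ satisfies
\begin{equation}\label{e_gam}
C_a\cap\Gamma=\emptyset .
\end{equation}
To see this, write $Z$ additively and give it a norm. Choose $R\ge1$ such that $\|x\|\le R$ and $|n|\le R$ for all $(x,n)\in C_a\cap(Z\times\bb Z)$. Take $t>R$ and $\|s\|>R+2\|z\|$. Suppose that $(ns+n'z,\,n+n't)\in C_a$. Since $e\notin C_a$ and $t>R$, we have $n\ne0$. Also $|n'|\le(|n|+R)/t\le2|n|$. Hence $\|ns+n'z\|\ge|n|(\|s\|-2\|z\|)>R$, a contradiction. This proves \eqref{e_gam}.

Returning to multiplicative notation, put $s'=s^{t+1}z\an$, so that $(s',1)\in\Gamma$. In (d) at stage $a$, give the labels $(a,2)$ and $(a,3)$ the centres $(s,1)$ and $(s',1)$. A mark has each of these $a$-labels with probability $\pi=\bb P(\ell=a)/N_a$. Choose integers $n_0$ and then $b>a$ such that
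\begin{equation}\label{e_n0}
n_0\ge k^2(t+1)\pi^{-t-1},\qquad n_0\,\bb P(\ell\ge b)\le1/k .
\end{equation}

At the stages $a<j\le b$ we freeze all descendants of $(a,2)$ and $(a,3)$. Put $\Sigma=\{(s,1),(s',1)\}$, and take a finite set $\Delta\subseteq\Gamma$, containing $e$, that satisfies condition (i) of Lemma \ref{l_stage} for all $j\le b$. By \eqref{e_gam}, $C_a\cap\Delta^{b-a}=\emptyset$. Applying the lemma successively with $D=\Delta^{b-j}$, we obtain
\[
C_j\cap\Delta^{b-j}=\emptyset\qquad(a\le j\le b),
\]
where $\Delta^0=\{e\}$. In particular, $e\notin C_j$ throughout the block.

We impose one more condition on $\epsilon_b$. Identify cells with subsets of $G$, and let $Q$ be the compact set of products of at most $n_0$ elements taken from cells of stage $b-1$. For $(c,r)=(s,t+1)$ and for $(c,r)=(s',1)$, we require that
\begin{equation}\label{e_close}
|xwc^{-r}x\an|\le1/k
\end{equation}
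whenever $x\in Q$ and $w$ is a product of $r$ elements of the cell of stage $b$ about $c$. This holds when $\epsilon_b$ is small, and completes the block. The labels frozen in this block are not frozen in later ones.

\smallskip
\emph{Step 2: $\mu$ is not mixing.} Since $e\notin C_j$ for all $j$, the set $A\subseteq\widetilde G$ of \eqref{e_A} satisfies $C_0\cap AA\an=\emptyset$. Let $A^{(n)}=\{x\in G:(x,n)\in A\}$. Then $\mu^n(A^{(n)})>4/5$ by Lemma \ref{l_in}, and $O\cap A^{(n)}(A^{(n)})\an=\emptyset$.

Take an open neighbourhood $U$ of $e$ with $U\an Uz_0\subseteq O$, and a probability density $u$ carried by $U$. The probability measures $u*\mu^n$ and $u*\delta_{z_0}*\mu^n$ give mass greater than $4/5$ to the disjoint sets $UA^{(n)}$ and $Uz_0A^{(n)}$, respectively. Hence
\begin{equation}\label{e_non}
\|(u-u*\delta_{z_0})*\mu^n\|_1\ge1\qquad\text{for all }n .
\end{equation}

\smallskip
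\emph{Step 3: $\mu$ is ergodic.} Let $f$ be harmonic and left uniformly continuous, with $\|f\|_\infty\le1$. Consider the $k$-th block, and let $(c,r)$ be $(s,t+1)$ or $(s',1)$. We show that
\begin{equation}\label{e_per}
|f(c^r)-f(e)|\le3/k+\omega_f(1/k).
\end{equation}
The increments of the martingale $M_n=f(X_n)$ are orthogonal, so $\sum_n\bb E|M_{n+r}-M_n|^2\le r$. By \eqref{e_n0}, there is $n<n_0$ with $\bb E|M_{n+r}-M_n|^2\le\pi^r/k^2$.

Let $\cl E$ be the event that the marks with indices $n+1,\dots,n+r$ all have the $a$-label that was given the centre $c$ in Step 1, namely $(a,2)$ or $(a,3)$. It has probability $\pi^r$ and is independent of the first $n$ marks. By the Cauchy--Schwarz inequality,
\[
\bb E\big(|f(X_{n+r})-f(X_n)|\ \big|\ \cl E\big)\le1/k .
\]
On $\cl E$ we have $X_{n+r}=X_nw$, where $w$ is a product of $r$ elements of the cell of stage $b$ about $c$. As $c$ is central,
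\[
X_{n+r}=(X_nwc^{-r}X_n\an)\,c^rX_n .
\]
By \eqref{e_n0}, $X_n\in Q$ with probability at least $1-1/k$. So \eqref{e_close} gives
\[
\bb E\big(|f(X_{n+r})-f(c^rX_n)|\ \big|\ \cl E\big)\le\omega_f(1/k)+2/k .
\]
Finally, by independence and harmonicity, $\bb E(f(X_n)\,|\,\cl E)=f(e)$ and $\bb E(f(c^rX_n)\,|\,\cl E)=f(c^r)$. This proves \eqref{e_per}.

Apply \eqref{e_per} to $f$ with $(s,t+1)$, and to $f(z_k\,\cdot\,)$ with $(s',1)$. The latter function has the same modulus $\omega_f$, since $z_k$ is central. As $z_ks'=s^{t+1}$, we obtain
\[
|f(z_k)-f(e)|\le6/k+2\,\omega_f(1/k).
\]
Therefore $f(z)=f(e)$ for $z$ in a dense subset of $Z$, and so for all $z\in Z$. The same applies to the left translates of $f$. Thus $f$ descends to a bounded continuous function on $G/Z$, harmonic for a measure of full support. The Choquet--Deny theorem holds for all measures on nilpotent groups of step two \cite{gu}, so $f$ is constant.

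\smallskip
\emph{Step 4: $\mu$ is weakly mixing.} Lin and Wittmann \cite{lw} proved that a probability measure on a metrisable nilpotent group is weakly mixing if and only if it is ergodic and is not carried by a coset of a proper closed normal subgroup. Our measure is ergodic and has full support.
\end{proof}

\section{Harmonic operators}\label{s_op}

Let $\rho$ be the right regular representation of $G$. As in \cite{akt}, put
\[
\Theta(\mu)(T)=\int_G\rho_rT\rho_r^*\,d\mu(r),\qquad T\in\cl B(L^2(G)),
\]
and let $\theta(\mu)$ be the predual map on the trace class. The space $\widetilde{\cl H}(\mu)$ consists of the fixed points of $\Theta(\mu)$, and $\Theta(\mu)$ acts on multiplication operators as $P_\mu$. The following standard observation links it with the preceding sections.

\begin{proposition}\label{p_op}
For a probability measure $\mu$ on $G$, the following are equivalent:
\begin{enumerate}
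\item[(i)] $\mu$ is a Choquet--Deny measure;
\item[(ii)] $\widetilde{\cl H}(\mu)=\rho(G_\mu)'$;
\item[(iii)] $\widetilde{\cl H}(\mu)$ is a subalgebra of $\cl B(L^2(G))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (i), and let $T\in\widetilde{\cl H}(\mu)$. For every trace class operator $\eta$, the function $g\mapsto\langle\rho_gT\rho_g^*,\eta\rangle$ is bounded, continuous and harmonic, hence constant on $G_\mu$. This gives (ii). Restricting (ii) to multiplication operators gives (i), and (ii) clearly implies (iii). If (iii) holds and $T\in\widetilde{\cl H}(\mu)$, then $T^*$ and $T^*T$ are harmonic, so
\[
\int_G(\rho_rT\rho_r^*-T)^*(\rho_rT\rho_r^*-T)\,d\mu(r)=\Theta(\mu)(T^*T)-T^*T=0 .
\]
Thus $T$ commutes with $\rho_r$ for all $r$ in the support of $\mu$, and (ii) follows.
\end{proof}

Together with Theorem \ref{th_supp}, this yields the following.

\begin{corollary}
Let $G$ be a second countable locally compact group.
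\begin{enumerate}
\item[(i)] The non-commutative Poisson boundary of every non-degenerate probability measure on $G$ equals $\vn(G)$ if and only if $G$ has no proper absorbing subgroup.
\item[(ii)] The space $\widetilde{\cl H}(\mu)$ is a subalgebra of $\cl B(L^2(G))$ for every probability measure $\mu$ if and only if, for every closed subsemigroup $S$, every $S$-absorbing subgroup contains $S$.
\end{enumerate}
\end{corollary}

Finally, a trivial non-commutative Poisson boundary does not force the powers of $\theta(\mu)$ to converge, even when $\mu$ has full support.

\begin{corollary}
Let $G$ and $\mu$ be as in Theorem \ref{th_mix}. Then $\widetilde{\cl H}(\mu)=\vn(G)$, and the Ces\`aro means of $\theta(\mu)^n\eta$ tend to zero in trace norm for every $\eta$ that annihilates $\vn(G)$. For some such $\eta$, however, $\|\theta(\mu)^n\eta\|\ge1$ for all $n$.
\end{corollary}

\begin{proof}
The equality follows from Proposition \ref{p_op}. By the Hahn--Banach theorem, the preannihilator of $\vn(G)$ is then the closure of the range of $\mathrm{id}-\theta(\mu)$, and on this space the Ces\`aro means tend to zero. Take $u$ and $z_0$ as in \eqref{e_non}, let $\eta_0$ be the vector state of $\sqrt u$, and put $\eta=\eta_0-\theta(\delta_{z_0})\eta_0$. Then $\eta$ annihilates $\vn(G)$. The restriction of $\theta(\mu)^n\eta$ to the multiplication operators is $(u-u*\delta_{z_0})*\mu^n$, whose norm is at least $1$.
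\end{proof}

\end{document}
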